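\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\rep}{\operatorname{rep}}
\newcommand{\lca}{\operatorname{lca}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}

\begin{document}
\title{On-line Suffix Tree Construction Takes\\ $\Theta(\log\log n)$ Time per Character, for Every Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{on-line suffix tree construction}, characters are prepended to a text one at a time, and the suffix tree has to be updated after each of them. Kopelowitz showed that $O(\log\log n+\log\log|\Sigma|)$ worst-case expected time per character suffices for a text of length $n$ over an alphabet $\Sigma$. No bound below $\log\log n$ is known for any alphabet, and it has long been open whether the tree can be built in \emph{real time}, that is, in constant time per character.

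This paper answers the question in the negative. It is shown that $\Omega(\log\log n)$ worst-case expected time per character is necessary, already for a binary alphabet. The bound is unconditional. It holds in the cell-probe model with words of polylogarithmic size, for randomized algorithms that may err, with no restriction on space, and even if the algorithm only reports the string depth at which the new leaf is attached. It also holds if the algorithm may lag $(\log n)^{1-\eps}$ characters behind the input, for any fixed $\eps>0$.

A variant of the known constructions matches the bound with no dependence on the alphabet. Hence the worst-case cost of a character is $\Theta(\log\log n)$ for every alphabet with at least two letters. The lower bound extends to on-line suffix sorting, to the longest repeating suffix, and to counting distinct substrings.
\end{abstract}

\section{Introduction}\label{sec:intro}

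The suffix tree is the standard tool for \emph{text indexing}. When the text arrives one character at a time, one would like the tree to be ready after every character. As is customary, characters are taken to be prepended, so that each of them adds exactly one suffix. Over a fixed alphabet, Weiner's algorithm~\cite{Weiner73} then takes constant amortized time per character, but a single character may take linear time. A construction is \emph{real-time} if every character takes constant time. The search for one was already described as three decades old by Amir, Kopelowitz, Lewenstein, and Lewenstein in~\cite{AKLL05}.

Those authors obtained $O(\log n)$ worst-case time per character, where $n$ is the length of the text. Breslauer and Italiano in~\cite{BI13} obtained $O(\log\log n)$ for a constant alphabet, and Kopelowitz in~\cite{Kop12} obtained $O(\log\log n+\log\log|\Sigma|)$ worst-case expected time for a general alphabet $\Sigma$. Deterministic bounds for larger alphabets followed: $O(\log\log n)$ for $|\Sigma|=O(\log^{1/4}n)$ by Kucherov and Nekrich~\cite{KN17}, and $O(\log\log n+(\log\log|\Sigma|)^2/\log\log\log|\Sigma|)$ by Fischer and Gawrychowski~\cite{FG15}. K\"oppl and Kucherov in~\cite{KK26} survey these results and apply them to other on-line problems. Very recently, Kucherov and Nekrich in~\cite{KN26} gave an index for integer alphabets with constant update time, with high probability. Their index does not maintain the topology of the suffix tree, and it keeps up to $\log n$ recent characters in a separate buffer. For the suffix tree itself, every known bound contains the term $\log\log n$.

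The main result here is that this term cannot be removed. \emph{Every on-line suffix tree construction needs $\Omega(\log\log n)$ worst-case expected time per character, even on binary texts, and even if it may lag $(\log n)^{1-\eps}$ characters behind the input} (Theorem~\ref{thm:lower} and Corollary~\ref{cor:apps}). In particular there is no real-time construction, and the running times of~\cite{BI13}, \cite{Kop12}, and~\cite{KN17} are optimal for words of polylogarithmic size.

To complete the picture, Theorem~\ref{thm:upper} gives an $O(\log\log n)$ bound that does not depend on the alphabet. It holds with high probability in linear space, and deterministically in space $O(n^{1+\eps})$ for alphabets of polynomial size. This upper bound is a light variation on~\cite{BI13,Kop12,KN17}. The new ideas of the paper are in the lower bound, which concerns the following problem.

\subsection{The Longest Repeated Prefix Problem}\label{sec:model}

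Let $\rep(T)$ be the length of the longest prefix of $T$ that also occurs at another position of $T$, and let $T_j$ be the text after $j$ characters have been prepended. In the \emph{Longest Repeated Prefix Problem} (LRPP) one has to report $\rep(T_j)$ for $j=1,2,\ldots$ as the characters arrive. Since $\rep(T_j)$ is the string depth of the parent of the new leaf, an on-line suffix tree solves the LRPP.

\paragraph{The Model:} The lower bound is proven in the cell-probe model~\cite{Yao81}. The memory consists of cells of $w$ bits with addresses of $w$ bits. A \emph{probe} reads a cell and may overwrite it. Step $j$ receives the $j$th character, makes a finite adaptive sequence of probes, and may produce output. All other computation is free. Every step knows $n$, $j$, and a shared random string, on which the initial memory may also depend. Any other information passes between steps through the memory.

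An algorithm has \emph{cost} $t$ if, for every text of length at most $n$ and every step, the expected number of probes in that step is at most $t$. This is the worst-case expected time of~\cite{Kop12}. It has \emph{lag} $\delta$ if its answer for $T_j$ is given in one of the steps $j,\ldots,j+\delta$. It has \emph{error} $1/3$ if, for every text and every $j$, this answer is correct with probability at least $2/3$. A word RAM algorithm with worst-case expected time $t$ has cost $O(t)$.

\paragraph{Earlier Lower Bounds:} Searching for a predecessor in near-linear space takes $\Omega(\log\log n)$ time, by P\v{a}tra\c{s}cu and Thorup~\cite{PT06}. The known constructions rely on such searches, and this is pointed out in~\cite{KN26} as an obstacle to maintaining the tree exactly. It does not exclude a construction that avoids them. Cell-probe bounds are known for other on-line string problems, such as Hamming distance~\cite{CJS13}. To the best of our knowledge, no super-constant bound was known for suffix trees over a constant alphabet.

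Three ideas are borrowed from earlier lower bounds. Updates are arranged in geometrically shrinking epochs, as in the chronogram method of Fredman and Saks~\cite{FS89}. Frequently probed cells are given away for free, as in~\cite{PT06}. Probes are charged to the nodes of a binary tree over time, as in the work of P\v{a}tra\c{s}cu and Demaine~\cite{PD06}.

\subsection{The Difficulties}

The natural plan is to write a set of keys into the text and then to prepend a query key, so that $\rep$ reveals its longest match. There are three difficulties with this plan.

The first is that no static lower bound applies. For a fixed binary text, a precomputed automaton of linear size follows the longest match in constant time per character. The hardness has to come from the order in which the keys are written. Here the keys form a random prefix code, and they are written from the longest to the shortest. The length of the codeword that matches the query is selected by $h=\Theta(\log\log n)$ random binary decisions, each of which halves an interval of possible lengths. Cells written before the keys of an interval cannot depend on its decision. Cells written after them are too few to record it for most queries. So the first probe that reaches the interval is made blindly, and with probability about $1/2$ it lands in the wrong half.

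The second difficulty is that the last claim is false if probes are located by the time at which their cell was written, since that time may itself depend on the decision. Instead, a probe is located by the fraction of queries that make the same probe. This quantity can be estimated without knowing the decision (Section~\ref{sec:sim}).

The third difficulty is that a binary query key is spelled out over many steps, which together have ample time to answer it. This is handled by exploiting the fact that the beginning of the key arrives last. The work done on the end of the key is shared by too many queries to help a typical one. The work done on its beginning is done before the algorithm is told which of several independent sets of keys is being queried. Only a short final stretch of steps remains, and it has to carry out many searches.

\subsection{Consequences and Limits}

If the text is reversed, the LRPP is the problem of reporting the longest repeating suffix of a text that grows to the right. The $O(\log\log n)$ bound of~\cite{KK26} for this problem on small alphabets is therefore optimal. Corollary~\ref{cor:apps} treats suffix sorting and the number of distinct substrings.

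Two questions are not settled here. One is whether a lag of $\log n$ or more, as in the buffer of~\cite{KN26}, permits the exact tree to be maintained in constant time. The other is whether $O(\log\log n)$ time is possible for alphabets of polynomial size both deterministically and in linear space. Since $\rep(T_j)>0$ exactly when the new character has been seen before, this would yield an insertion-only dictionary with the same guarantees, improving on Andersson and Thorup~\cite{AT07}.

\section{On-line Suffix Tree Construction}\label{sec:upper}

This section proves the upper bound, and the later sections do not depend on it. The model is the word RAM, characters fit in $O(1)$ words, and the bound $n$ on the length of the text is assumed to be known. (Otherwise, a copy of the structure for the bound $2n$ is built in the background, as usual.) The text $T$ ends with a unique character $\$$.

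The algorithm searches an Euler tour of the tree, as in~\cite{BI13}, and it stores only those Weiner links that lead to nodes, as in~\cite{KN17}. It never compares characters by order and does not keep the suffixes sorted, which is why the alphabet does not affect the running time. Two known structures are used.

\begin{lemma}[from~\cite{Kop12}]\label{lem:polp}
A list of $O(n)$ elements with disjoint subsets can be maintained under the following operations: insert an element next to a given one, add an element to a subset, and find the predecessor of a given list element in a given subset. Each operation takes $O(\log\log n)$ time and $O(\log\log n)$ operations on a dictionary of $O(n)$ keys of $O(\log n)$ bits. Apart from the dictionary, the structure is deterministic and uses $O(n)$ words.
\end{lemma}

This is Theorem~5.1 of~\cite{Kop12}, with the hash tables of its tries, which are its only randomized component, collected into one dictionary. A mirror copy provides successor queries.

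\begin{lemma}[from~\cite{CH05}]\label{lem:lca}
A rooted tree can be maintained in linear space under leaf insertions, edge subdivisions, and lowest common ancestor ($\lca$) queries, in deterministic constant worst-case time per operation.
\end{lemma}

Nodes are identified with their strings. Each node stores its length, its parent, one child, and one suffix below it. The text is kept in an array, and the dictionary maps a node and a character to the corresponding child.

For $\sigma\in\Sigma$, a node $v$ is \emph{$\sigma$-marked} if $\sigma v$ is also a node, and in that case the dictionary stores a link from $(v,\sigma)$ to $\sigma v$. Every node that begins with $\sigma$ arises in this way, by the existence of suffix links. The $\sigma$-marked nodes are closed under $\lca$: if $\sigma v'$ and $\sigma v''$ are nodes and neither is a prefix of the other, then the tree branches at $\sigma\lca(v',v'')$.

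The list of Lemma~\ref{lem:polp} contains an Euler tour of the tree, written as a pair of parentheses for each node. For each of its marks $\sigma$, a node also has two \emph{tokens}, which belong to a subset $S_\sigma$. They lie inside the parentheses of the node, one before and one after the parentheses of all its children. The list has $O(n)$ elements, since each mark corresponds to a different node $\sigma v$.

\subsection{Phase 1: Finding the Attachment Point}

Suppose that $\sigma$ is prepended to $T$. If the dictionary shows that $\sigma$ is new, then an empty set $S_\sigma$ is created and the new leaf is attached to the root. Otherwise, let $v$ be the lowest ancestor of the leaf $T$ whose subtree contains a $\sigma$-marked node, or equivalently a $\sigma$-marked leaf. The common prefix of $\sigma T$ and an older suffix $\sigma T'$ is $\sigma\lca(T,T')$. So the new leaf has to be attached at the string $\sigma v$.

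Let $p^-$ and $p^+$ be the owners of the nearest tokens of $S_\sigma$ before and after the leaf $T$, ignoring one that does not exist. Both $\lca(T,p^-)$ and $\lca(T,p^+)$ have a $\sigma$-marked node in their subtree. At least one of the two tokens lies inside the parentheses of $v$. Hence $v$ is the deeper of these two ancestors.

\subsection{Phase 2: Finding the Edge}

If $v$ is $\sigma$-marked, then its link leads to the node $\sigma v$. Otherwise, by closure under $\lca$, some $\sigma$-marked node $u$ below $v$ is an ancestor of all the $\sigma$-marked nodes below $v$. Then $\sigma u$ is the highest node that has $\sigma v$ as a prefix, and the edge entering $\sigma u$ is the one to be split.

By the choice of $v$, the node $u$ is not an ancestor of $T$. So the tokens of $S_\sigma$ inside the parentheses of $v$ all lie on one side of $T$, and the nearest of them belongs to $u$. Thus $u$ is the one of $p^-$ and $p^+$ that lies below $v$, which is tested by an $\lca$ query.

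\subsection{Phase 3: Updating the Structures}

If an edge is split, the parentheses of the new node are inserted immediately around those of $\sigma u$. The parentheses of the new leaf are inserted immediately after those of an existing child of its parent. The leaf $T$ becomes $\sigma$-marked, and so does $v$ if an edge was split. These are the only new marks, and their tokens are inserted immediately inside the respective parentheses. The three phases together make $O(1)$ calls to Lemmas~\ref{lem:polp} and~\ref{lem:lca} and $O(1)$ further dictionary operations.

The dictionary of Dietzfelbinger and Meyer auf der Heide~\cite{DM90} uses linear space and takes constant time per operation, in expectation and with high probability. If $|\Sigma|=n^{O(1)}$, then all keys have $O(\log n)$ bits, and one may instead use a trie of constant depth whose nodes are lazily initialized arrays of size $n^{\eps}$. This gives the following.

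\begin{theorem}\label{thm:upper}
For every alphabet whose characters fit in $O(1)$ words, the suffix tree can be maintained on-line in $O(n)$ space, with each character taking $O(\log\log n)$ time in expectation and with high probability. If $|\Sigma|=n^{O(1)}$, then for every fixed $\eps>0$ it can be maintained deterministically in $O(n^{1+\eps})$ space and $O(\log\log n)$ worst-case time per character.
\end{theorem}

\section{The Hard Texts}\label{sec:texts}

The hard texts use the four letters $0$, $1$, $\#$, and $\diamond$. They are converted to binary in Section~\ref{sec:bottom}. Fix $0<\eps<1$, let $n$ be sufficiently large, and let logarithms be in base $2$. Set
\[
D=\lceil(\log n)^{1-\eps}\rceil,\qquad b=\lceil(\log n)^{\eps/4}\rceil,\qquad h=\lfloor\tfrac{\eps}{5}\log\log n\rfloor,\qquad L=2^h,\qquad k=(DL+1)b .
\]
Let $R=2^\rho$ be the smallest power of two with $R\ge kh/D$, and set
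\[
\Lambda=(RDL+1)b,\qquad m=D+\rho+\Lambda .
\]
Then $R=O(Lbh)$ and $1\le\rho\le D$. Moreover,
\begin{equation}\label{eq:size}
m=O(DL^2b^2h)=O\big((\log n)^{1-\eps/10}\log\log n\big)=o(\log n).
\end{equation}
There will be $R$ independent \emph{groups}, each consisting of $D$ prefix codes, and each code will use $L$ different lengths.

\subsection{Random Prefix Codes}

Consider the group with index $\beta\in\{0,\ldots,R-1\}$. For every integer $e$ let
\[
\lambda_e=(\beta DL+e+1)b ,
\]
where the dependence on $\beta$ is suppressed. The integers $e\in[0,DL)$ are the \emph{epochs} of the group. For $0\le i<D$, the epochs in $[iL,(i+1)L)$ belong to \emph{code $i$}. Halving this interval repeatedly gives a complete binary tree of height $h$ whose leaves are single epochs. From now on, a \emph{node} is an interval $I=[l,r)$ of size at least $2$ in one of these $D$ trees.

Each node $I=[l,r)$ receives an independent, uniformly random function
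\[
\xi_I:\bits^{\lambda_l}\to\bits ,
\]
called its \emph{decisions}. For a longer string $y$, the notation $\xi_I(y)$ refers to the prefix of $y$ of length $\lambda_l$. The value $0$ \emph{points to} the lower half of $I$, and the value $1$ to the upper half.

A string $q\in\bits^{\lambda_{DL}}$ defines a \emph{path} in each of the $D$ trees. The path starts at the root, and from each node $I$ it moves to the half that $\xi_I(q)$ points to. Let $f_i(q)$ be the epoch at which the path of code $i$ ends.

A word $y\in\bits^{\lambda_e}$, where $e$ is an epoch of code $i$, is a \emph{codeword} of code $i$ if, for every node $I$ containing $e$, the decision $\xi_I(y)$ points to the half containing $e$. This is well defined because such a node has $l\le e$. Two facts follow from the definition.
\begin{itemize}
\item Exactly one prefix of $q$ is a codeword of code $i$, namely the one of length $\lambda_{f_i(q)}$. As this holds for every $q$, each code is prefix-free.
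\item The set of codewords of length $\lambda_e$ depends only on the decisions of the nodes that contain $e$.
\end{itemize}

\subsection{The Building Stage}

Over all groups and epochs, each of the lengths $b,2b,\ldots,RDLb$ is used exactly once. The \emph{building stage} goes through these lengths in decreasing order. For each length it goes through all binary words $y$ of that length in a fixed order, and prepends a \emph{slot} of exactly $m$ letters for each of them. If $y$ is a codeword of code $i$ in group $\beta$, the slot is
\[
\#^{D-i}\,\langle\beta\rangle\,y\,\diamond\cdots\diamond ,
\]
where $\langle\beta\rangle$ is $\beta$ written with $\rho$ bits. Since $|y|<\Lambda$, the slot ends with at least one $\diamond$. If $y$ is not a codeword, the slot is $\diamond^m$.

\subsection{The Query Stage}

Next, a group $\beta$ and a string $z\in\bits^\Lambda$ are chosen uniformly and independently, and the string
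\[
\diamond^D\,\#^D\,\langle\beta\rangle\,z
\]
is prepended. Its letters arrive from right to left, in three parts.
\begin{itemize}
\item \emph{Part 1} consists of the last $\Lambda-k$ bits of $z$.
\item \emph{Part 2} consists of the first $k$ bits of $z$.
\item \emph{Part 3} consists of the remaining $\rho+2D\le 3D$ letters.
\end{itemize}
The length of the text does not depend on the random choices. It is at most $2m2^{\Lambda}$, which is less than $n/4$ by~\eqref{eq:size}.

From here on, epochs, codes, nodes, and the lengths $\lambda_e$ refer to the queried group $\beta$. Let $q$ be the prefix of $z$ of length $\lambda_{DL}$. Notice that $k\le\lambda_{DL}\le\Lambda$.

\begin{lemma}\label{lem:answer}
Let $0\le i<D$, and let $T$ be the text when exactly $D-i$ of the letters $\#$ of the query stage have arrived. Then $\rep(T)=D-i+\rho+\lambda_{f_i(q)}$.
\end{lemma}

\begin{proof}
The text begins with $\#^{D-i}\langle\beta\rangle z$. In any other occurrence of $\#^{D-i}\langle\beta\rangle$, the letters $\#$ form the end of the run of $\#$ in some slot. So these occurrences correspond exactly to the codewords $y$ of the codes $i'\le i$ of group $\beta$. The letter after $y$ is $\diamond$, and $|y|<|z|$. Hence such an occurrence extends the match by exactly the length of the longest common prefix of $y$ and $z$.

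Let $y^*$ be the codeword of code $i$ that is a prefix of $q$. It extends the match by $|y^*|=\lambda_{f_i(q)}$. The codewords of the codes $i'<i$ are shorter than $y^*$, and no other codeword of code $i$ has $y^*$ as a prefix. So $y^*$ gives the longest match.
\end{proof}

Call this value the \emph{answer for code $i$}. It determines $f_i(q)$, and an algorithm with lag at most $D$ gives all $D$ answers during Part~3.

\section{Simulating the Query Stage}\label{sec:sim}

Fix an algorithm with word size $w\le2^{(\log n)^{\eps/5}}$ that has cost $t$ on the hard texts and gives each of the $D$ answers during Part~3, with error at most $1/3$. The goal is to show that $t=\Omega(h)$, so assume that $t\le h$. Let
\[
s=\lceil Dh/30\rceil .
\]
All of $w,t,s,m,D$, and $L$ are $2^{o(b)}$, and this is used without further comment.

This section constructs, for each node $I$, a simulation of the query stage that uses very little information about $\xi_I$. The simulation usually follows the algorithm up to the first probe that is relevant to $I$.

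Let $\omega$ consist of the random string of the algorithm, the index $\beta$, the decisions of all other groups, and the bits of $z$ after $q$. Given $\omega$, the decisions $\xi=(\xi_I)_I$ of group $\beta$ and the string $q$ are independent and uniform. Let $Y_I$ consist of $\omega$ and all $\xi_J$ with $J\ne I$.

\subsection{Snapshots of the Memory}

Let $M$ be the memory at the end of the building stage. For $0\le e\le DL$, let $M_e$ be the memory at the moment when the slots of all words of length at least $\lambda_e$ have been prepended, and no others. Let $W_e$ be the set of cells written between that moment and the end of the building stage. Then
\[
W_0\subseteq W_1\subseteq\cdots\subseteq W_{DL},\qquad\text{and}\qquad M(a)=M_e(a)\ \text{ for every address } a\notin W_e .
\]
For a node $I=[l,r)$, \emph{the memory $M_r$ is determined by $Y_I$}, because the slots that precede it in time do not depend on $\xi_I$.

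With $\omega$ and $\xi$ fixed, let $C$ be the set of cells that are probed in Part~1 for at least one value of $q$.

\begin{lemma}\label{lem:few}
Conditioned on any value of $\beta$,
\[
\E|W_e|\le 2mt\,2^{\lambda_e-b}\qquad\text{and}\qquad \E|C|\le mt\,2^{\lambda_0-b}.
\]
\end{lemma}

\begin{proof}
The slots that follow $M_e$ are those of the words of lengths $\lambda_e-b,\lambda_e-2b,\ldots,b$. There are at most $2\cdot2^{\lambda_e-b}$ of them, and each takes $m$ steps. Part~1 does not see the first $k$ bits of $q$, so it has $2^{\lambda_{DL}-k}=2^{\lambda_0-b}$ possible inputs. Each of them takes at most $m$ steps.
\end{proof}

\subsection{The Real Run}

It is convenient to view the query stage as a procedure that only reads $M$. Each probe makes one read. The writes of the query stage are remembered on the side, and they take precedence over the values read. In addition, Part~3 is made to perform exactly $s$ reads, by cutting it off or by adding dummy reads at its end. The result is called the \emph{real run}. With $\omega$ and $\xi$ fixed, let $a_j(q)$ be the address of the $j$th read of Part~3, for $1\le j\le s$.

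Code $i$ is \emph{spoiled} if at least one of the following happens in the original query stage:
\begin{enumerate}
\item the answer for code $i$ is not correct;
\item Part~3 makes more than $s$ probes;
\item Part~2 probes a cell of $W_{(i+1)L}\setminus W_{iL}$.
\end{enumerate}

\begin{lemma}\label{lem:spoiled}
The expected number of spoiled codes is at most $D\,(1/3+91t/h)$.
\end{lemma}

\begin{proof}
The first event has probability at most $1/3$ for each code. The second has probability at most $3Dt/s\le90t/h$, by Markov's inequality.

The set $W_{(i+1)L}\setminus W_{iL}$ consists of the cells whose last write in the building stage occurred during the slots of code $i$ of group $\beta$. So the number of codes for which the third event happens is at most the number of probes in Part~2 to cells last written during group $\beta$. The building stage and Parts~1 and~2 are independent of $\beta$, and each cell is last written during at most one group. Hence the expected number of such probes is at most $kt/R\le Dt/h$.
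\end{proof}

\subsection{The Level of a Read}

For every integer $g$ let $\theta_g=2^{-\lambda_g+b/2}$, so that $\theta_{g+1}=2^{-b}\theta_g$. Let $X$ be a function that maps each $q\in\bits^{\lambda_{DL}}$ to an address. The \emph{popularity} $\pi_X(a)$ of an address $a$ is the fraction of the strings $q$ with $X(q)=a$. The \emph{level of $X$ at $q$} is the integer $g$ for which
\[
\theta_{g+1}\le\pi_X(X(q))<\theta_g .
\]
For example, a lookup in a table indexed by the first $\lambda_e$ bits of $q$ has level $e$. Let $g_j(q)$ be the level of $a_j$ at $q$.

The next lemma says that where two functions agree, their levels almost always nearly agree. This holds no matter how often the functions differ elsewhere.

\begin{lemma}\label{lem:levels}
Let $X$ and $X'$ be two such functions, and let $q$ be uniform. The probability that $X(q)=X'(q)$ while the levels of $X$ and $X'$ at $q$ differ by at least $2$ is at most $2\cdot2^{-b}$.
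\end{lemma}

\begin{proof}
Suppose that $X(q)=X'(q)=a$ and that the level of $X'$ exceeds that of $X$ by at least $2$. Then $\pi_{X'}(a)<2^{-b}\pi_X(a)$. The probability that $X'(q)$ is an address with this property is at most $\sum_a2^{-b}\pi_X(a)=2^{-b}$. The other case is symmetric.
\end{proof}

\subsection{The Simulation for a Node}

Fix $\omega$, $\xi$, and a node $I=[l,r)$. The \emph{$I$-run} executes the same read-only procedure as the real run, for all values of $q$ side by side, but its reads are answered as follows.
\begin{itemize}
\item In Parts~1 and~2, a read of address $a$ returns $M(a)$ if $a\in C\cup W_l$, and $M_r(a)$ otherwise.
\item In Part~3, suppose that the first $j-1$ reads have been answered for every $q$. This defines the address $a^I_j(q)$ of the $j$th read, for every $q$. Let $g^I_j(q)$ be the level of the function $a^I_j$ at $q$. The read returns $M(a^I_j(q))$ if $g^I_j(q)<l$, and $M_r(a^I_j(q))$ otherwise.
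\end{itemize}

\begin{lemma}\label{lem:advice}
There is a string $A_I$, determined by $(\omega,\xi)$ and taking values in a fixed prefix-free set, such that $Y_I$ and $A_I$ determine the $I$-run for every $q$. Conditioned on any value of $\beta$, its expected length is at most $2^{\lambda_l-b/3}$.
\end{lemma}

\begin{proof}
Let $P_j$ be the set of addresses of popularity at least $\theta_l$ under $a^I_j$. Then $|P_j|\le1/\theta_l=2^{\lambda_l-b/2}$, and $g^I_j(q)<l$ exactly when $a^I_j(q)\in P_j$. The string $A_I$ consists of two lists of pairs $(a,M(a))$. The first is for $a\in C\cup W_l$, and the second is for $a\in P_1\cup\cdots\cup P_s$. Each pair is preceded by a $1$ and each list is followed by a $0$, which makes the encoding prefix-free.

Since $Y_I$ determines $M_r$, it determines Parts~1 and~2 of the $I$-run for every $q$, given the first list. If the first $j-1$ reads of Part~3 are known for every $q$, then so are the function $a^I_j$ and its levels. The values returned by the $j$th read are then found in $M_r$ or in the second list. The first claim follows by induction on $j$. By Lemma~\ref{lem:few}, and since $\lambda_l\ge\lambda_0\ge b$,
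\[
\E|A_I|\le(2w+1)\big(3mt\,2^{-b}+s\,2^{-b/2}\big)2^{\lambda_l}+2\le2^{\lambda_l-b/3}.\qedhere
\]
\end{proof}

The node $I$ is \emph{exceptional} if, for the actual string $q$ and some $1\le j\le s$, one of the following holds:
\begin{enumerate}
\item[(a)] $g^I_j(q)\ge r$ and $a^I_j(q)\in W_r$;
\item[(b)] $a^I_j(q)=a_j(q)$ and $|g^I_j(q)-g_j(q)|\ge2$.
\end{enumerate}

\begin{lemma}\label{lem:exceptional}
The expected number of exceptional nodes is $o(1)$.
\end{lemma}

\begin{proof}
Fix $I$, $j$, $\omega$, and $\xi$. This fixes $W_r$ and the functions $a_j$ and $a^I_j$, while $q$ is still uniform. In event~(a), the address $a^I_j(q)$ is a member of $W_r$ whose popularity is less than $\theta_r$. So (a) has probability at most $\theta_r|W_r|$, which averages to at most $2mt\,2^{-b/2}$ by Lemma~\ref{lem:few}. Event~(b) has probability at most $2\cdot2^{-b}$ by Lemma~\ref{lem:levels}. Summing over the fewer than $DL$ nodes and the $s$ values of $j$ gives $2^{-b/2+o(b)}$.
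\end{proof}

\begin{lemma}\label{lem:faithful}
Let $I$ be a node of code $i$. Suppose that code $i$ is not spoiled and that $I$ is not exceptional.
\begin{enumerate}
\item If none of $g^I_1(q),\ldots,g^I_s(q)$ lies in $I$, then the $I$-run gives the correct answer for code $i$.
\item Otherwise, the first $j$ with $g^I_j(q)\in I$ satisfies $|g^I_j(q)-g_j(q)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=[l,r)$. A cell read by the real run in Part~1 lies in $C$. A cell read by the real run in Part~2 either lies in $W_{iL}\subseteq W_l$ or lies outside $W_{(i+1)L}\supseteq W_r$, because code $i$ is not spoiled. For all these cells the rule of the $I$-run returns the value in $M$. By induction on the reads, the two runs coincide in Parts~1 and~2.

In Part~3, a read of the $I$-run with level less than $l$ returns the value in $M$ by definition. A read with level at least $r$ is made outside $W_r$, since (a) does not happen, and so it also returns the value in $M$. Hence the two runs coincide until a read with level in $I$ is made, and that read has the same address in both.

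If there is no such read, the $I$-run gives the answer of the real run. This answer is given within $s$ reads and is correct, because code $i$ is not spoiled. If the first such read is the $j$th, then $a^I_j(q)=a_j(q)$, and the claim follows since (b) does not happen.
\end{proof}

\section{Counting the Probes}\label{sec:count}

The $I$-run is now used to form a \emph{guess} $\phi_I\in\bits$ for the decision $\xi_I(q)$. Let $I$ be a node of code $i$.
\begin{itemize}
\item If some level $g^I_j(q)$ lies in $I$, then $\phi_I$ points to the half of $I$ that contains the first such level.
\item Otherwise, if the $I$-run gives an answer for code $i$ that corresponds, by Lemma~\ref{lem:answer}, to an epoch in $I$, then $\phi_I$ points to the half that contains this epoch.
\item In all remaining cases, $\phi_I=0$.
\end{itemize}
There is a \emph{mistake} at $I$ if $I$ lies on one of the $D$ paths of $q$ and $\phi_I\ne\xi_I(q)$. The expected number of mistakes is bounded below and then above.

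\subsection{Mistakes Are Frequent}

The following is a standard fact: a short description of a random table says little about a random entry. A proof is included for completeness.

\begin{lemma}\label{lem:guess}
Let $\zeta:\bits^\mu\to\bits$ be a uniformly random function, let $q$ be a uniformly random binary string of a fixed length at least $\mu$, and let $Y$ be a random variable, the three being independent. Let $A$ be a function of $(\zeta,Y)$ with values in a prefix-free set, and suppose that $\E|A|\le\alpha2^\mu$, where $\alpha>0$. Then every function $\psi$ with values in $[-1,1]$ satisfies
\[
\E\big[\psi(q,Y,A)\,(-1)^{\zeta(q)}\big]\le\sqrt{2\alpha},
\]
where $\zeta$ is applied to the first $\mu$ bits of $q$.
\end{lemma}

\begin{proof}
Let $N=2^\mu$ and $u=N\sqrt{2\alpha}$, and first condition on $Y$. For a string $v$ in the prefix-free set and $p\in\bits^\mu$, let $\psi_v(p)$ be the average of $\psi(q,Y,v)$ over the strings $q$ that begin with $p$. Put
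\[
S_v=\frac1N\sum_p\psi_v(p)(-1)^{\zeta(p)} .
\]
The quantity to be bounded is $\E S_A$. For a fixed $v$ the terms of $S_v$ are independent, and $\cosh x\le \exp(x^2/2)$ gives $\E\exp(uS_v)\le\exp(u^2/(2N))$. By Kraft's inequality,
\[
\E\big[2^{-|A|}\exp(uS_A)\big]\le\sum_v2^{-|v|}\,\E\exp(uS_v)\le\exp(u^2/(2N)).
\]
This also holds without the conditioning on $Y$. Jensen's inequality now gives $u\,\E S_A\le(\ln2)\,\E|A|+u^2/(2N)$. Hence $\E S_A\le\alpha N/u+u/(2N)=\sqrt{2\alpha}$.
\end{proof}

\begin{lemma}\label{lem:many}
The expected number of mistakes is at least $Dh/2-o(1)$.
\end{lemma}

\begin{proof}
Condition on $\beta$. For a node $I=[l,r)$, let $\chi_I$ be $1$ if $I$ lies on a path of $q$, and $0$ otherwise. It is determined by $q$ and the decisions at the proper ancestors of $I$, and hence by $(q,Y_I)$. By Lemma~\ref{lem:advice}, the guess $\phi_I$ is determined by $(q,Y_I,A_I)$. Apply Lemma~\ref{lem:guess} with $\zeta=\xi_I$, $Y=Y_I$, $A=A_I$, $\alpha=2^{-b/3}$, and $\psi=\chi_I(-1)^{\phi_I}$. This gives
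\[
\Pr[\text{mistake at }I]=\tfrac12\E\chi_I-\tfrac12\E\big[\chi_I(-1)^{\phi_I}(-1)^{\xi_I(q)}\big]\ge\tfrac12\E\chi_I-2^{-b/6}.
\]
Each of the $D$ paths contains $h$ nodes, so $\sum_I\chi_I=Dh$. Summing over the fewer than $DL$ nodes proves the lemma.
\end{proof}

\subsection{Mistakes Cost Probes}

\begin{lemma}\label{lem:charge}
For every outcome of the random choices, at most $3s$ mistakes occur at nodes that are not exceptional and whose code is not spoiled.
\end{lemma}

\begin{proof}
For a node $I$ on a path of $q$, call the half of $I$ that the path does not enter its \emph{discarded half}. The discarded halves along one path are pairwise disjoint, and different codes use disjoint epochs. So all $Dh$ discarded halves are pairwise disjoint.

Consider a mistake at a node $I$ of code $i$, where $I$ is not exceptional and code $i$ is not spoiled. If no level $g^I_j(q)$ were in $I$, then by Lemma~\ref{lem:faithful} the guess would point to the half containing $f_i(q)$, and it would be correct. So there is a first $j$ with $g^I_j(q)\in I$, and since the guess is wrong, this level lies in the discarded half of $I$. Charge the mistake to $j$.

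By Lemma~\ref{lem:faithful}, the discarded half of $I$ contains one of the three integers $g_j(q)-1$, $g_j(q)$, and $g_j(q)+1$. These integers are defined by the real run and do not depend on $I$. By disjointness, each of the $s$ values of $j$ is charged at most three times.
\end{proof}

\subsection{The Bottom Line}\label{sec:bottom}

A spoiled code accounts for at most $h$ mistakes, and an exceptional node for at most one. Combining Lemmas~\ref{lem:spoiled}, \ref{lem:exceptional}, \ref{lem:many}, and~\ref{lem:charge},
\[
\frac{Dh}{2}-o(1)\;\le\;3s+Dh\Big(\frac13+\frac{91t}{h}\Big)+o(1).
\]
Since $3s\le Dh/10+3$, dividing by $Dh$ gives $91t/h\ge1/15-o(1)$. Thus $t\ge h/1400$ for all sufficiently large $n$.

It remains to pass to a binary alphabet. Encode the four letters by
\[
\#\mapsto1100,\qquad0\mapsto0000,\qquad1\mapsto0100,\qquad\diamond\mapsto0010,
\]
and write $\widehat T$ for the encoding of $T$. The string $11$ occurs in $\widehat T$ only at the start of a block that encodes $\#$. So if $T$ begins with $\#$, then every occurrence of a prefix of $\widehat T$ of length at least $2$ is aligned with the blocks. It follows that $\rep(T)=\lfloor\rep(\widehat T)/4\rfloor$.

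The texts in Lemma~\ref{lem:answer} all begin with $\#$, and the encoded hard texts have length at most $n$. A binary algorithm with cost $t$ and lag at most $D$ therefore gives an algorithm of the kind fixed in Section~\ref{sec:sim}, with cost $4t$. Finally, the answers that were used are all $O(m)=o(\log n)$. As $h=\lfloor\frac\eps5\log\log n\rfloor$, this proves the main result.

\begin{theorem}\label{thm:lower}
For every $0<\eps<1$ there is a $c>0$ such that the following holds for all sufficiently large $n$. Every randomized cell-probe algorithm that solves the LRPP on binary texts of length at most $n$, with word size $w\le2^{(\log n)^{\eps/5}}$, lag at most $(\log n)^{1-\eps}$, and error at most $1/3$, has cost at least $c\log\log n$. The same holds if it only has to report $\min\{\rep(T_j),\lfloor\log n\rfloor\}$.
\end{theorem}

The theorem applies directly to any construction that keeps the string depths of the nodes. The last statement shows that omitting them does not help.

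\begin{cor}\label{cor:apps}
Fix $0<\eps<1$, and consider a word RAM with $\log n\le w\le(\log n)^{O(1)}$. An algorithm that always correctly reports any one of the following for $j=1,2,\ldots$, in this order and with lag at most $(\log n)^{1-\eps}$, needs $\Omega(\log\log n)$ worst-case expected time per character on binary texts:
\begin{enumerate}
\item the change in the topology of the suffix tree, that is, the new nodes together with the existing node that receives the leaf $T_j$ or the lower endpoint of the edge that is split;
\item the lexicographic predecessor of $T_j$ among the older suffixes;
\item the number of distinct substrings of $T_j$.
\end{enumerate}
In particular, by Theorem~\ref{thm:upper}, the worst-case expected time per character of on-line suffix tree construction is $\Theta(\log\log n)$, for every alphabet with at least two letters that fit in $O(1)$ words.
\end{cor}

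\begin{proof}
For every $j$, store the first $\lfloor\log n\rfloor$ characters of $T_j$ in one word. The length of the common prefix of two suffixes, capped at $\lfloor\log n\rfloor$, can then be found with $O(1)$ probes.

In the first case, record for each node one suffix below it. The suffix recorded at the reported existing node has a common prefix of length exactly $\rep(T_j)$ with $T_j$. In the second case, keep the suffixes in a sorted linked list. The report gives both neighbors of $T_j$, and one of them has a common prefix of length $\rep(T_j)$ with it. In the third case, the number of distinct substrings grows by exactly $j-\rep(T_j)$ when the $j$th character is added.

In each case $\min\{\rep(T_j),\lfloor\log n\rfloor\}$ is obtained with $O(1)$ additional probes per character and per report. Each report takes the RAM at least one unit of time, so the cost grows by at most a constant factor, and Theorem~\ref{thm:lower} applies.
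\end{proof}

{\small
\begin{thebibliography}{AKLL05}

\bibitem[AKLL05]{AKLL05}
A.~Amir, T.~Kopelowitz, M.~Lewenstein, and N.~Lewenstein.
\newblock Towards real-time suffix tree construction.
\newblock In {\em Proc.\ SPIRE}, pages 67--78, 2005.

\bibitem[AT07]{AT07}
A.~Andersson and M.~Thorup.
\newblock Dynamic ordered sets with exponential search trees.
\newblock {\em J. ACM}, 54(3), 2007.

\bibitem[BI13]{BI13}
D.~Breslauer and G.~F. Italiano.
\newblock Near real-time suffix tree construction via the fringe marked ancestor problem.
\newblock {\em J. Discrete Algorithms}, 18:32--48, 2013.

\bibitem[CH05]{CH05}
R.~Cole and R.~Hariharan.
\newblock Dynamic LCA queries on trees.
\newblock {\em SIAM J. Comput.}, 34(4):894--923, 2005.

\bibitem[CJS13]{CJS13}
R.~Clifford, M.~Jalsenius, and B.~Sach.
\newblock Tight cell-probe bounds for online Hamming distance computation.
\newblock In {\em Proc.\ SODA}, 2013. arXiv:1207.1885.

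\bibitem[DM90]{DM90}
M.~Dietzfelbinger and F.~Meyer auf der Heide.
\newblock A new universal class of hash functions and dynamic hashing in real time.
\newblock In {\em Proc.\ ICALP}, pages 6--19, 1990.

\bibitem[FG15]{FG15}
J.~Fischer and P.~Gawrychowski.
\newblock Alphabet-dependent string searching with wexponential search trees.
\newblock In {\em Proc.\ CPM}, 2015. arXiv:1302.3347.

\bibitem[FS89]{FS89}
M.~L. Fredman and M.~E. Saks.
\newblock The cell probe complexity of dynamic data structures.
\newblock In {\em Proc.\ STOC}, pages 345--354, 1989.

\bibitem[KK26]{KK26}
D.~K\"oppl and G.~Kucherov.
\newblock Near-real-time solutions for online string problems.
\newblock In {\em Proc.\ CPM}, 2026. arXiv:2602.15311.

\bibitem[KN17]{KN17}
G.~Kucherov and Y.~Nekrich.
\newblock Full-fledged real-time indexing for constant size alphabets.
\newblock {\em Algorithmica}, 79(2):387--400, 2017. arXiv:1302.4016.

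\bibitem[KN26]{KN26}
G.~Kucherov and Y.~Nekrich.
\newblock Real-time string indexing in optimal time.
\newblock arXiv:2611.13950, 2026.

\bibitem[Kop12]{Kop12}
T.~Kopelowitz.
\newblock On-line indexing for general alphabets via predecessor queries on subsets of an ordered list.
\newblock In {\em Proc.\ FOCS}, 2012. arXiv:1208.3798.

\bibitem[PD06]{PD06}
M.~P\v{a}tra\c{s}cu and E.~D. Demaine.
\newblock Logarithmic lower bounds in the cell-probe model.
\newblock {\em SIAM J. Comput.}, 35(4):932--963, 2006.

\bibitem[PT06]{PT06}
M.~P\v{a}tra\c{s}cu and M.~Thorup.
\newblock Time-space trade-offs for predecessor search.
\newblock In {\em Proc.\ STOC}, pages 232--240, 2006.

\bibitem[Wei73]{Weiner73}
P.~Weiner.
\newblock Linear pattern matching algorithms.
\newblock In {\em Proc.\ 14th Symposium on Switching and Automata Theory}, pages 1--11, 1973.

\bibitem[Yao81]{Yao81}
A.~C. Yao.
\newblock Should tables be sorted?
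\newblock {\em J. ACM}, 28(3):615--628, 1981.

\end{thebibliography}
}

\end{document}
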